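\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Lie}{\mathsf{Lie}}
\newcommand{\ext}{\bigwedge\nolimits}
\newcommand{\SF}[1]{\mathbb S_{#1}}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SP}{Sp}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Speh}{Speh}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{conjecture}[proposition]{Conjecture}

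\title[Higher homology of the Lie Lie algebra]{The higher homology of the $\Lie$ Lie algebra and $\GL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The symplectic invariants in the homology of the $\Lie$ Lie algebra compute the rational cohomology of the groups $\Out(F_n)$. The abelianization accounts for the top degree $2n-3$, and this paper concerns the degrees below it. For $n\geq 15$ we prove that $H_d(\Out(F_n);\Q)\to H_d(\GL_n(\Z);\Q)$ is zero for $0<d<2n-5$, and that its rank in degree $2n-5$ is exactly the dimension of the space of cusp forms of weight $n-1$. In degree $2n-4$ its rank grows at least quadratically along even $n$. So the Betti numbers of $\Out(F_n)$ are unbounded in codimensions one and two. With coefficients in the determinant, we find all modular forms of weight $n$ in degree $n-1$, and we show that there is no homology below degree $n-o(n)$.
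\end{abstract}

\maketitle

\section{Introduction}
Write $\mathfrak h^+$ for the positive degree part of the $\Lie$ Lie algebra, the Lie algebra of symplectic derivations of a free Lie algebra, taken in the limit of infinite genus. By Kontsevich's theorem \cite{K,CV}, the degree $2n-2$ part of $PH_v(\mathfrak h^+)^{\SP}$ is $H^{2n-2-v}(\Out(F_n);\Q)$. Let $\rho\colon\Out(F_n)\to\GL_n(\Z)$ be the action on the abelianization of $F_n$, and put $s_w=\dim\mathcal S_w$, where $\mathcal S_w$ is the space of cusp forms of weight $w$ for $\SL_2(\Z)$. The main result is the following.

\begin{theorem}\label{thm:main}
Let $n\geq 15$. The map $\rho_*\colon H_d(\Out(F_n);\Q)\to H_d(\GL_n(\Z);\Q)$
\begin{enumerate}
\item is zero for $0<d<2n-5$,
\item has rank exactly $s_{n-1}$ for $d=2n-5$,
\item has rank at least $s_ns_{n-2}$ for $d=2n-4$.
\end{enumerate}
\end{theorem}

A main reason to compute the abelianization of $\mathfrak h^+$ is the hope of assembling its elements into homology classes of $\Out(F_n)$ \cite{CKV1,CKV2,CHKV,C}. Many cycles can be built this way, and the difficulty is to show that they do not bound. Borinsky and Vogtmann proved that $\Out(F_n)$ has a great deal of rational homology \cite{BoV}, but their Euler characteristic argument does not say in which degrees.

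Few classes have been located below the virtual cohomological dimension $2n-3$. Kupers, Miller and Patzt recently proved that the Morita class in $H_{2n-4}(\Out(F_n);\Q)$ is nonzero for every even $n\geq4$ \cite{KMP}. Computers have found one class in $H_8(\Out(F_7);\Q)$ \cite{Bar} and two more in $H_{12}(\Out(F_8);\Q)$. They also show that $H_{2n-5}(\Out(F_n);\Q)=0$ for $n\leq 8$ \cite{GVW}. Since $s_w=w/12+O(1)$ for even $w$, Theorem~\ref{thm:main} gives the following.

\begin{corollary}
As $n\to\infty$,
\begin{align*}
\dim H_{2n-5}(\Out(F_n);\Q)&\geq n/12-O(1)&&\text{for $n$ odd},\\
\dim H_{2n-4}(\Out(F_n);\Q)&\geq n^2/144-O(n)&&\text{for $n$ even}.
\end{align*}
Thus $PH_2(\mathfrak h^+)^{\SP}$ and $PH_3(\mathfrak h^+)^{\SP}$ have graded pieces of unbounded dimension.
\end{corollary}

In particular, the stability in fixed codimension proposed by Church, Farb and Putman \cite{CFP} fails for $\Out(F_n)$ in codimensions one and two.

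Igusa proved that $\rho_*$ vanishes stably \cite{I}, and the Morita classes also lie in its kernel \cite{CHKV}. The upper bounds in Theorem~\ref{thm:main} come from the following statement about $\GL_n(\Z)$ alone.

\begin{theorem}\label{thm:gl}
Let $n\geq15$. The restriction $H^d(\GL_\infty(\Z);\Q)\to H^d(\GL_n(\Z);\Q)$ is onto for $d<2n-5$. For $d=2n-5$ its cokernel has dimension $s_{n-1}$.
\end{theorem}

This doubles the slope of the range given by Li and Sun \cite{LS}, which holds for all congruence subgroups. Like them, and like Deng in his work near the top degree \cite{Deng}, we use Franke's filtration.

The odd version of the Lie graph complex computes the homology of $\Out(F_n)$ with coefficients in $\det\circ\rho$. Here our classes appear in about half the degree.

\begin{theorem}\label{thm:odd}\
\begin{enumerate}
\item For even $n\geq 4$, $\dim H_{n-1}(\Out(F_n);\det)\geq s_n+1$.
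\item For $n\geq2$, $H_d(\Out(F_n);\det)=0$ whenever $d<n-\sqrt n-8n/\log_2 n$.
\end{enumerate}
\end{theorem}

The group in (1) was shown to be nonzero in \cite{KMP}. Our bound is the dimension of the space of all modular forms of weight $n$. The two parts together show that the optimal vanishing line for this complex has slope exactly one.

\subsection{Reduction to small rank}
Conant found that $\rho$ induces an isomorphism on $H^3$ in rank $3$, for polynomial coefficients of even degree \cite{C}. The heart of this paper is a partial analogue in rank $4$, below the top degree. Let $L_r$ be the standard representation of $\GL_r$.

\begin{theorem}\label{thm:rank4intro}
Let $V=\SF{(k,k)}(L_4)$. The map
$$\rho^*\colon H^d(\GL_4(\Z);V^*)\to H^d(\Out(F_4);V^*)$$
has rank at least $s_{k+3}$ for $d=3$, and at least $s_{k+4}s_{k+2}$ for $d=4$.
\end{theorem}

We pass from rank $4$ to rank $4+k$ by attaching $k$ new edges to a graph and letting both ends of each edge travel around cycles. This is a form of the assembly of \cite{CKV2,CHKV}. It uses exactly half of the dimensions of the unipotent radical $\Hom(\Z^k,\Z^4)$. For that reason the assembled cycle is detected by an Eisenstein series on the unitary axis, where there are no poles. Theorem~\ref{thm:odd} comes from rank $2$ in the same way, with only one end of each edge moving. The use of Eisenstein series to extend classes from a parabolic subgroup is due to Harder and Schwermer; see \cite{FS}.

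\subsection{Hairy graphs and the groups $\Gamma_{n,s}$}
A class in $H^d(\Out(F_n);\SF\lambda(L_n)^*)$ gives a copy of the $\Sigma_{|\lambda|}$-representation conjugate to $\lambda$ in $H^{d+|\lambda|}(\Gamma_{n,|\lambda|})$. It also gives a copy of $[\lambda]_{\SP}$ in $H_{2n-2-d}(\mathfrak h^+)$ \cite{CKV2,CHKV}. Hence Theorems~\ref{thm:odd} and~\ref{thm:rank4intro} imply:

\begin{corollary}
The multiplicity of $[k,k]_{\SP}$ is at least $s_{k+3}$ in $H_3(\mathfrak h^+)_{2k+6}$, and at least $s_{k+4}s_{k+2}$ in $H_2(\mathfrak h^+)_{2k+6}$. For even $n\geq4$, the multiplicity of $[1^n]_{\SP}$ in $H_{n-1}(\mathfrak h^+)_{3n-2}$ is at least $s_n+1$.
\end{corollary}

\section{Definitions}

\subsection{Conventions}
Ranks do not change under extension of scalars, so we work over $\C$. We also write $\rho$ for the map $\Aut(F_n)\to\GL_n(\Z)$. For $n\geq2$ and any coefficients, the map $H^*(\Out(F_n))\to H^*(\Aut(F_n))$ is injective. This follows by transfer, since $\chi(F_n)\neq0$; compare \cite[Theorem 2.4]{CHKV}.

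We use the Eichler--Shimura isomorphism in the following form. For even $m>0$ and any $a$, the cuspidal part of $H^1(\GL_2(\Z);\sym^mL_2\otimes\det^a)$ is a sum of lines, one for each normalized eigenform in $\mathcal S_{m+2}$.

\subsection{Automorphic cohomology}\label{sec:auto}
All automorphic forms have level one. Let $\mathcal A_n$ be the space of automorphic forms on $\GL_n(\Z)\R_{>0}\backslash\GL_n(\R)$, and abbreviate $H^*(\mathfrak{sl}_n,O(n);X)$ to $H^*(X)$. We use the same abbreviation for a product of general linear groups. If $E$ is a finite dimensional representation, then $H^*(\mathcal A_n\otimes E)\cong H^*(\GL_n(\Z);E)$ \cite{F}.

Let $P=MN$ be the block upper triangular subgroup of type $(n_1,\dots,n_l)$. Let $\delta$ be its modular character, and let $A$ be the identity component of the center of $M(\R)\cap\SL_n(\R)$. Write $I_P$ for normalized induction. We need the following standard facts.

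\smallskip
\noindent\textbf{(A) Induced modules} \cite[III.3.3]{BW}, \cite{FS}. Suppose that $\Sigma$ is an automorphic module for $M$, and that $A$ acts on $\Sigma\otimes\delta^{1/2}$ by a character $\chi$. Let $H^j(\fn;E)_\chi$ be the subspace on which $A$ acts by $\chi^{-1}$. Then
$$H^*(I_P\Sigma\otimes E)\cong\Big(\bigoplus_j H^{*-j}\big(\Sigma\otimes H^j(\fn;E)_\chi\big)\Big)\otimes\ext^*\mathfrak a^*.$$
There is also a decomposition
$$H^*(P(\Z);E)=\bigoplus_jH^{*-j}(M(\Z);H^j(\fn;E)).$$
The natural map from the first group to the second is the evident one on $\ext^0\mathfrak a^*$. Restriction from $\GL_n(\Z)$ to $P(\Z)$ is induced by the constant term along $P$. The generalized $\chi$-eigenspace of the constant term contributes only to the summands with coefficients in $H^*(\fn;E)_\chi$.

\smallskip
\noindent\textbf{(B) Eisenstein series} \cite{MW2}, \cite[\S6]{BL}. A form on the Levi subgroup $\GL_r\times\GL_{n-r}$ has \emph{exponent} $a$ if, after removing the factor $\delta^{1/2}$, the scalars $x>0$ in $\GL_r$ act with generalized eigenvalue $x^a$. Proper constant terms of square integrable forms have negative exponents. For the constant function the exponent is $-r(n-r)/2$.

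Let $\sigma_i$ lie in the discrete spectrum of $\GL_{n_i}$. The Eisenstein series
$$\Eis\colon I_P\big(\sigma_1|\det|^{t_1}\boxtimes\dots\boxtimes\sigma_l|\det|^{t_l}\big)\to\mathcal A_n$$
is meromorphic in $t$. It is holomorphic at $t=0$, where it is a map of modules. Its constant term along the parabolic of type $(r,n-r)$ is a sum over the tuples $(r_i)$ with $0\le r_i\leq n_i$ and $\sum r_i=r$. The term for $(r_i)$ is an Eisenstein series on $\GL_r\times\GL_{n-r}$, built from the constant terms of type $(r_i,n_i-r_i)$ of the $\sigma_i$. If these have exponents $a_i$, then the term has exponent $\sum(a_i+r_it_i)$.

\smallskip
\noindent\textbf{(C) The discrete spectrum} \cite{MW1,Speh,VZ}. Each representation in the discrete spectrum of $\GL_N$ occurs once. It has the form $\Speh(\pi,m)$, where $N=am$ and $\pi$ is cuspidal on $\GL_a$. If $a=1$ it is the trivial character, because the level is one. With any finite dimensional coefficients, the cohomology of $\Speh(\pi,m)$ vanishes below degree
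\begin{equation}\label{eq:lowest}
\tfrac14\big(N(N-m)+N-m_0\big),\qquad m_0=\begin{cases}m&\text{$a$ odd},\\0&\text{$a$ even}.\end{cases}
\end{equation}
For cusp forms on $\GL_2$, $\GL_3$ and $\GL_4$ this number is $1$, $2$ and $4$. For $\Speh(\pi,2)$ on $\GL_4$ it is $3$.

\subsection{Passing from rank $r$ to rank $n$}\label{sec:res}
Fix $p\in\{1,2\}$, $k\geq7$ and $0\leq d\leq6$. Put
$$r=2p,\qquad n=r+k,\qquad V=\SF{(k^p)}(L_r).$$
Let $Q$ be the parabolic of type $(r,k)$, and let $N=\Hom(\Z^k,\Z^r)$ be the integer points of its unipotent radical.

Restrict a class $c\in H^{d+pk}(\GL_n(\Z);\det^p)$ to $\GL_r(\Z)\ltimes N$. The result has components in the groups
$$H^{d+pk-j}\big(\GL_r(\Z);\ext^j\fn^*\otimes\det{}^p\big),$$
and it is invariant under $\SL_k(\Z)$. By the dual Cauchy formula, $\ext^j\fn^*$ has $\SL_k$-invariants only when $j=ik$, and then they form the representation $\SF{(k^i)}(L_r)^*$. The virtual cohomological dimension of $\GL_r(\Z)$ is at most $6$, so only $i=p$ can occur. We obtain a map
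$$\res\colon H^{d+pk}(\GL_n(\Z);\det{}^p)\to H^d(\GL_r(\Z);V^*\otimes\det{}^p).$$

\begin{lemma}\label{lem:assemble}
If $\rho^*\res(c)$ is nonzero on $\Aut(F_r)$, then $\rho^*c$ is nonzero on $\Aut(F_n)$.
\end{lemma}
\begin{proof}
Write $F_n=F_r*\langle y_1,\dots,y_k\rangle$. The automorphisms $y_i\mapsto u_i^{-1}y_iv_i$ with $u_i,v_i\in F_r$, where we require $u_i=1$ if $p=1$, form a subgroup $F_r^{pk}$. The group $G=\Aut(F_r)\ltimes F_r^{pk}$ lies in $\Aut(F_n)$ and maps onto $\GL_r(\Z)\ltimes N$.

The top cohomology of $F_r^{pk}$ is $(L_r^*)^{\otimes pk}$, in degree $pk$. So the Hochschild--Serre spectral sequence has an edge map
$$H^{d+pk}(G;\det{}^p)\to H^d\big(\Aut(F_r);(L_r^*)^{\otimes pk}\otimes\det{}^p\big).$$
By naturality it sends $\rho^*c$ to the image of $\rho^*\res(c)$ under the coefficient map
$$V^*\subset\ext^{pk}\fn^*\to(L_r^*)^{\otimes pk}.$$
The product of the matrix entries in the first $p$ rows is an element of $V^*\subset\ext^{pk}\fn^*$. Up to sign, it maps to $(e_1^*)^{\otimes k}$ if $p=1$, and to $(e_1^*\otimes e_2^*-e_2^*\otimes e_1^*)^{\otimes k}$ if $p=2$. Thus the coefficient map is nonzero. As $V^*$ is irreducible, the map is split injective.
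\end{proof}

\begin{definition}
A class in $H^d(\GL_r(\Z);V^*\otimes\det^p)$ is \emph{unitary} if it is the image under $\Eis$ of a class in $H^d(I_P\sigma\otimes V^*\otimes\det^p)$. Here $\sigma=\sigma_1\boxtimes\dots\boxtimes\sigma_l$ lies in the discrete spectrum, $t=0$, and $P=\GL_r$ is allowed.
\end{definition}

\begin{lemma}\label{lem:extend}
Every unitary class lies in the image of $\res$.
\end{lemma}
\begin{proof}
A scalar $x>0$ in $\GL_r$ acts on $\ext^j\fn^*$ by $x^{-j}$, and $\delta_Q^{1/2}(x)=x^{pk}$. So in (A), the exponent $a$ corresponds to $j=pk+a$. Also $\GL_k$ acts on the subspace $V^*\otimes\det^p$ of $\ext^{pk}\fn^*\otimes\det^p$ by $\det^{2p}$, which is trivial on $\mathfrak{sl}_k$ and on $O(k)$. Hence by (A), a class $u\in H^d(I_P\sigma\otimes V^*\otimes\det^p)$ determines a class
$$\tilde u\in H^{d+pk}\big(I_Q(I_P\sigma\boxtimes 1)\otimes\det{}^p\big).$$
The module appearing here is induced from the discrete data $\sigma_1,\dots,\sigma_l,1$. So $c=\Eis(\tilde u)$ is defined, by (B).

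Consider the constant term along $Q$. There is one tuple with $r_{l+1}=0$, and it contributes $\Eis(u)$ to $\res(c)$. Every other tuple has $0<r_{l+1}\leq r<k$. Its exponent is therefore negative, and it contributes nothing to the summand $j=pk$. Thus $\res(c)=\Eis(u)$.
\end{proof}

\section{Rank 2}
This section proves Theorem~\ref{thm:odd}.

\subsection{Cusp forms}
We may assume here that $n\geq12$, since otherwise $s_n=0$. Take $p=d=1$ and $k=n-2$. The cuspidal part of $H^1(\GL_2(\Z);\sym^kL_2^*\otimes\det)$ has dimension $s_n$, and it is spanned by unitary classes. It injects into the cohomology of $\Aut(F_2)$, because a surjection of groups is injective on $H^1$.

By Lemmas~\ref{lem:assemble} and~\ref{lem:extend}, it lifts to a subspace $\mathcal E\subset H^{n-1}(\GL_n(\Z);\det)$ of dimension $s_n$ on which $\rho^*$ is injective. For $n<12$ we put $\mathcal E=0$.

\subsection{The Eisenstein class}
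Let $n\geq4$ be even. The automorphisms $x_i\mapsto x_ix_1$, for $2\leq i\leq n$, generate a subgroup $U\cong\Z^{n-1}$ of $\Aut(F_n)$. The map $\rho$ identifies $U$ with the integer points of the unipotent radical of the parabolic $P$ of type $(1,n-1)$.

The restriction of a class $c\in\mathcal E$ to $U$ is determined by the restriction of $\res(c)$ to the unipotent subgroup of $\GL_2(\Z)$. This is zero, as $\res(c)$ is cuspidal. So the next lemma finishes part (1).

\begin{lemma}
Some class in $H^{n-1}(\GL_n(\Z);\det)$ is nonzero on $U$.
\end{lemma}
\begin{proof}
Let $X$ be the symmetric space. Since $n$ is even, the volume form of the unipotent radical defines a closed $\det$-valued form $\eta$ on $P(\Z)\backslash X$. Its coefficients lie in $I_P(|\cdot|^{(n-1)/2}\boxtimes|\det|^{-1/2})$. At this point the Eisenstein series, an Epstein series, has at most a simple pole, and its residues are constant functions.

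Let $x$ be the coordinate on $A$, and let $\epsilon$ be the constant Laurent coefficient of $\Eis(x^z\eta)$ at $z=0$. We have
$$d\Eis(x^z\eta)=z\Eis(x^z\,d\log x\wedge\eta),$$
so $d\epsilon$ is an invariant $n$-form on $X$. The inverse transpose $\theta$ acts on invariant $n$-forms by $(-1)^n=1$. Hence $\epsilon-\theta^*\epsilon$ is closed.

Now integrate this form over the torus belonging to $U$ at height $x$. A part of the constant term with exponent $a$ contributes $x^{a-(n-1)/2}$ times a polynomial in $\log x$. By (B), the constant term of $\epsilon$ is $\eta$ plus a term of exponent $-(n-1)/2$. The form $\theta^*\epsilon$ is an Eisenstein series for the type $(n-1,1)$ and the data $|\det|^{1/2}\boxtimes|\cdot|^{-(n-1)/2}$. So its exponents are $-(n-3)/2$ and $-(n-1)/2$. As $n\geq4$, these are less than $(n-1)/2$. The integral does not depend on $x$, and letting $x\to\infty$ shows that it equals $\int\eta\neq0$.
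\end{proof}

\subsection{Vanishing}
The argument for part (2) adapts the use of odd symmetries in \cite{HV2}. By transfer it is enough to treat $\Aut(F_n)$.

The cubes in the spine of Auter space are given by a marked pointed graph $G$ and a forest $T\subset G$. The dimension of the cube is the number of edges of $T$. The \emph{degree} of $G$ is $\sum(|v|-2)$, summed over the vertices other than the basepoint $*$. By the Degree Theorem \cite{HV1}, every class in $H_d(\Aut(F_n);\det)$ is represented by $d$-cubes whose graphs have degree at most $d$. In such a cube, $T$ is a maximal tree and there are exactly $d$ vertices besides $*$, all trivalent.

Call the closure of a component of $G-*$ a \emph{block}. Suppose that a block has rank $m$, and that the corresponding component of $G-*$ has first Betti number $b$. Then the block has $m-1+b$ trivalent vertices. It follows that at least $n-d$ blocks have $b=0$.

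Suppose that two of these blocks are isomorphic, together with their parts of $T$, and have rank $m$. Exchanging them acts on the orientation of the cube by $(-1)^{m-1}$ and on $\det H_1(G)$ by $(-1)^m$. So the cube is zero in the twisted chain complex.

In a nonzero cube, therefore, the blocks with $b=0$ are pairwise non-isomorphic. Such a block of rank $m$ is a trivalent tree with $m+1$ leaves, together with a subset of its $2m-1$ edges. There are at most $4^{m-1}2^{2m-1}$ of these. Hence at most $\sqrt n$ of the blocks have rank at most $\frac18\log_2n$. At most $8n/\log_2n$ blocks have larger rank. This gives $n-d\leq\sqrt n+8n/\log_2n$, and completes the proof of Theorem~\ref{thm:odd}.

\section{Cohomology of $\GL_4(\Z)$}\label{sec:gl4}
Fix $j\in\{1,2\}$ and $k\geq1$ with $k\equiv j \pmod 2$, and let $V=\SF{(k,k)}(L_4)$. Write $L_4=L'\oplus L''$, where both summands are planes. Let $P$ be the stabilizer of $L'$, so that $\fn=\Hom(L'',L')$. Kostant's theorem gives
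\begin{align*}
H_1(\fn;V)&=\sym^{k+1}L'\otimes\SF{(k,-1)}L'',\\
H_2(\fn;V)&=\big(\sym^{k+2}L'\otimes\SF{(k-1,-1)}L''\big)\oplus\big(\SF{(k+1,1)}L'\otimes\SF{(k,-2)}L''\big).
\end{align*}
Put $Z_j=\SF{(k+1-j,-1)}L''$. Then $\sym^{k+j}L'\otimes Z_j$ is the $Z_j$-isotypic part of $H_j(\fn;V)$.

The group $H^{j+2}(P(\Z);V^*)$ has the summand $H^2(\GL_2(\Z)^2;H^j(\fn;V^*))$, which is a sum of tensor products of two groups $H^1$. We call a class \emph{cuspidal} if it lies in this summand and is cuspidal in both factors. The space of cuspidal classes has the direct summand
$$\mathcal C_j=H^1_{\rm cusp}\big(\GL_2(\Z);(\sym^{k+j}L')^*\big)\otimes H^1_{\rm cusp}\big(\GL_2(\Z);Z_j^*\big).$$
Thus $\mathcal C_1\cong\mathcal S_{k+3}\otimes\mathcal S_{k+3}$ and $\mathcal C_2\cong\mathcal S_{k+4}\otimes\mathcal S_{k+2}$.

The next proposition is a case of the known description of Eisenstein cohomology for maximal parabolics; compare \cite{Speh,FS}. We give the proof because we need the classes to be unitary.

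\begin{proposition}\label{prop:gl4}
There is a subspace $\mathcal E_j\subset H^{j+2}(\GL_4(\Z);V^*)$ with the following properties.
\begin{enumerate}
\item It is spanned by unitary classes.
\item Its restriction to $P(\Z)$ is cuspidal, and the resulting map $\mathcal E_j\to\mathcal C_j$ is injective.
\item $\dim\mathcal E_1=s_{k+3}$ and $\dim\mathcal E_2=s_{k+4}s_{k+2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
The element $\operatorname{diag}(x,x,x^{-1},x^{-1})$ acts on $H^j(\fn;V^*)$ by $x^{-2j}$, and $\delta^{1/2}$ takes the value $x^4$ on it. Write $\pi_f$ for the cuspidal representation of an eigenform $f$.

Let $j=2$, and let $f$ and $g$ be eigenforms of weights $k+4$ and $k+2$. By (A), the group $H^4(I_P(\pi_f\boxtimes\pi_g)\otimes V^*)$ maps isomorphically onto the line of $f\otimes g$ in $\mathcal C_2$. Let $u$ be a generator. The constant term of $\Eis(u)$ is $u$ plus a term in $I_P(\pi_g\boxtimes\pi_f)$. Because the two weights differ, this second term gives a cuspidal class with coefficients in the other summand of $H^2(\fn;V^*)$. So we may take $\mathcal E_2$ to be the span of the classes $\Eis(u)$.

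Let $j=1$, and let $f$ be an eigenform of weight $k+3$. The constant term embeds $\Pi=\Speh(\pi_f,2)$ in
$$I=I_P\big(\pi_f|\det|^{-1/2}\boxtimes\pi_f|\det|^{1/2}\big).$$
By (A), $H^3(I\otimes V^*)$ maps isomorphically onto the line of $f\otimes f$ in $\mathcal C_1$. The module $I$ has length two, and $I/\Pi$ is the tempered representation induced from the discrete series of weights $k+4$ and $k+2$ \cite{Speh2,Tad}. A tempered representation of $\GL_4(\R)$ has no cohomology below degree $4$ \cite[III.5.1]{BW}. Hence
\begin{equation}\label{eq:speh}
H^3(\Pi\otimes V^*)\cong H^3(I\otimes V^*)\cong\C.
\end{equation}
We take $\mathcal E_1$ to be the span of the images of these lines.
\end{proof}

\section{Rank 4}
We keep the notation of Section~\ref{sec:gl4}. The following theorem says that the classes just constructed survive on $\Aut(F_4)$. Its proof is given in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:rank4}
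Let $c\in H^{j+2}(\GL_4(\Z);V^*)$. Suppose that the restriction of $c$ to $P(\Z)$ is cuspidal and has nonzero component in $\mathcal C_j$. Then $\rho^*c$ is nonzero in $H^{j+2}(\Aut(F_4);V^*)$.
\end{theorem}

Together with Proposition~\ref{prop:gl4}, this proves Theorem~\ref{thm:rank4intro}. It also gives the lower bounds of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:lower}
Let $n\geq11$. The map $\rho^*\colon H^d(\GL_n(\Z);\C)\to H^d(\Out(F_n);\C)$ has rank at least $s_{n-1}$ for $d=2n-5$, and at least $s_ns_{n-2}$ for $d=2n-4$.
\end{corollary}
\begin{proof}
Let $k=n-4$, and choose $j\in\{1,2\}$ with $j\equiv k\pmod 2$. Apply Section~\ref{sec:res} with $p=2$. By Lemma~\ref{lem:extend}, $\mathcal E_j$ lifts to a subspace of the cohomology of $\GL_n(\Z)$ in degree $j+2+2k=2n-6+j$. By Theorem~\ref{thm:rank4} and Lemma~\ref{lem:assemble}, $\rho^*$ is injective on this subspace. In the other of the two degrees the claimed bound is zero, since $s_w=0$ for odd $w$.
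\end{proof}

\section{Cohomology of $\GL_n(\Z)$ in low degrees}\label{sec:franke}
In this section we prove the upper bounds. Let $\mathcal B\subset\mathcal A_n$ be the summand with the same generalized infinitesimal character as the trivial representation. It carries all of the cohomology.

We use Franke's filtration \cite[Theorems 14 and 19]{F}. The module $\mathcal B$ has a finite filtration whose quotients are sums of direct summands of the modules
$$I_P\big(\sigma_1|\det|^{t_1}\boxtimes\dots\boxtimes\sigma_l|\det|^{t_l}\otimes\sym(\mathfrak a^*)\big),\qquad t_1\geq\dots\geq t_l,$$
where the $\sigma_i$ are discrete. Each unordered collection of pairs $(\sigma_i,t_i)$ occurs at most once. The terms with $P=\GL_n$ come from the square integrable forms. The cohomology of such a module is given by (A), with the factor $\ext^*\mathfrak a^*$ removed.

\begin{proposition}\label{prop:upper}
Let $n\geq15$. Then $H^d(\mathcal B/\C)=0$ for $d<2n-5$, and $\dim H^{2n-5}(\mathcal B/\C)\leq s_{n-1}$.
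\end{proposition}
\begin{proof}
Suppose that one of the modules above, other than the constants, has cohomology in a degree $d\leq2n-5$. Write $\sigma_i=\Speh(\pi_i,m_i)$, a representation of $\GL_{n_i}$.

By Kostant's theorem, the irreducible summands of $H^*(\fn)$ correspond to the partitions of the set $\{\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2\}$ into blocks $S_1,\dots,S_l$ of sizes $n_1,\dots,n_l$. The block $S_i$ is the infinitesimal character on the $i$th factor. The degree of the summand is the number of \emph{inversions}, meaning pairs $(a,b)\in S_i\times S_{i'}$ with $i<i'$ and $a<b$. So $d$ is the number of inversions plus the sum of the degrees contributed by the $\sigma_i$.

In a summand that contributes, the mean of $S_i$ is $-t_i$. Moreover $S_i$ is symmetric about its mean, because $\sigma_i$ is unitary. For $i<i'$, reflect $a$ and $b$ in the means of their blocks. Since the means are weakly increasing, this sends non-inversions to inversions. So at least half of the pairs in $S_i\times S_{i'}$ are inversions. Let $m=\max m_i$. Using \eqref{eq:lowest}, we get
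$$d\geq\frac12\sum_{i<i'}n_in_{i'}+\frac14\sum_in_i(n_i-m_i)=\frac14\Big(n^2-\sum_i n_im_i\Big)\geq\frac{n(n-m)}4.$$
Hence $e=n-m$ is at most $7$, and $m>n/2$. So the factor with $m_i=m$ is the trivial character of $\GL_m$, and its block $S$ consists of consecutive numbers. We have $e\geq1$, since the constants were excluded.

An element outside $S$ forms an inversion with all of $S$ or with none of it. Call it \emph{crossing} in the first case, and let $q$ be the number of crossing elements. At least half of every other block is crossing, so $1\leq q$ and $e\leq2q$. A block belonging to a trivial character lies on one side of $S$, so all of it is crossing.

The group $\GL_m$ acts on the Kostant summand by a power of $\det$ with the parity of $q$. The groups $H^*(\mathfrak{sl}_m,O(m);\det)$ vanish below degree $m$. So the factor $\GL_m$ and the inversions involving $S$ together contribute at least $2\lceil q/2\rceil m$ to $d$. Since $4m>2n$, we conclude that $q\leq2$ and $e\leq4$, and that
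$$d\geq 2n-2e+d',$$
where $d'$ is the contribution of the other factors and of the inversions among their blocks. This forces $e\geq 3$ and $d'\leq2e-5$.

Suppose $e=3$. Since $q\leq2$, the other factors are a cusp form on $\GL_3$, or a cusp form on $\GL_2$ and a character. In both cases $d'\geq2$, which is too large.

Suppose $e=4$. Then no other factor is a character. A cusp form on $\GL_4$ gives $d'\geq4$, and so do two cusp forms on $\GL_2$. The only remaining case is $\Speh(\pi,2)$, with $d'=3$, $q=2$ and $d=2n-5$. Its block has two elements on each side of $S$, so it is $\{\pm\frac{n-1}2,\pm\frac{n-3}2\}$. Therefore $t=0$, and $\pi=\pi_f$ for an eigenform $f$ of weight $n-1$. By \eqref{eq:speh}, each such $f$ contributes at most one dimension.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:gl}]
The algebra $H^*(\mathfrak{sl}_n,O(n);\C)$ is generated by the Borel forms, and these also generate the stable cohomology \cite{Bor}. So its image in $H^*(\GL_n(\Z);\C)=H^*(\mathcal B)$ is the image of the stable cohomology. The quotient by this image embeds in $H^*(\mathcal B/\C)$.

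Stable classes of positive degree vanish on $\Aut(F_n)$ \cite{I,G}, and hence on $\Out(F_n)$. So for $d>0$, the rank of $\rho^*$ is at most the dimension of the cokernel in Theorem~\ref{thm:gl}, which is at most $\dim H^d(\mathcal B/\C)$. Both theorems now follow from Proposition~\ref{prop:upper} and Corollary~\ref{cor:lower}.
\end{proof}

\section{Proof of Theorem~\ref{thm:rank4}}\label{sec:proof}
We treat the two factors $\GL_2(\Z)$ of the Levi subgroup in turn. For the factor acting on $L''$ we use a rose and a theta graph. For the factor acting on $L'$ we use Hodge theory.

\subsection{The rose and the theta graph}
Let $F$ be a finitely generated free group. We define two groups acting on $F*\langle y_1,y_2\rangle$ and fixing $F$.

The first is $R(F)=F^4\rtimes D$. Here $(u_1,v_1,u_2,v_2)\in F^4$ sends $y_i$ to $u_i^{-1}y_iv_i$, and $D$ is the group of signed permutations of $y_1,y_2$.

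The second is $T(F)=F^3\rtimes\Sigma_3$. To define its action, write $y_i=z_iz_3^{-1}$. The element $(u_1,u_2,u_3)\in F^3$ sends $z_i$ to $u_i^{-1}z_i$, and $\Sigma_3$ permutes $z_1,z_2,z_3$.

Let $\tau$ exchange $y_1$ and $y_2$. Then $F^3\rtimes\langle\tau\rangle$ is a subgroup of both groups, by the map $(u_1,u_2,u_3)\mapsto(u_1,u_3,u_2,u_3)$. Put
$$G(F)=T(F)*_{F^3\rtimes\langle\tau\rangle}R(F).$$
This group is functorial in $F$.

Identify $L''$ with the span of $y_1,y_2$, and let $N(F)=\Hom(\Z^2,H_1(F))$. The action on the Farey tree gives $\GL_2(\Z)=(\pm\Sigma_3)*_{\pm\langle\tau\rangle}D$. So the action on homology is a map of amalgams
$$G(F)\to \overline G(F)=N(F)\rtimes\GL_2(\Z).$$
Define
$$V(F)=\SF{(k,k)}\big(H_1(F;\C)\oplus L''\big),\qquad \mathcal M(F)=H_{j+1}(G(F);V(F)).$$
As $\GL_2(\Z)$ is virtually free, the spectral sequence for $\overline G(F)$ has two columns. This gives a natural map
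$$\psi_F\colon\mathcal M(F)\to H_{j+1}(\overline G(F);V(F))\to H_1\big(\GL_2(\Z);H_j(N(F);V(F))\big).$$

For $F=\Z$, Kostant's theorem for $\GL_3$ gives $H_j(N(\Z);V(\Z))=Z_j$. This group is homogeneous of degree $k+j$ in the generator $w$ of $H_1(F)$. Put $Z=H_1(\GL_2(\Z);Z_j)$.

\begin{lemma}\label{lem:circle}
The map $\psi_\Z\colon\mathcal M(\Z)\to Z$ is onto.
\end{lemma}
\begin{proof}
Write $N$ for $N(\Z)\otimes\C$. Let $S=w^k\sym^kL''$ be the part of $V(\Z)$ of highest degree in $w$. The group $N(\Z)$ acts trivially on $S$. The Lie algebra $j$-chains of degree $k+j$ in $w$ are exactly $\ext^jN\otimes S$. So the map $\ext^jN\otimes S=H_j(N(\Z);S)\to Z_j$ is onto, and it splits. It is therefore enough to show that
\begin{equation}\label{eq:onto}
H_{j+1}(G(\Z);S)\to H_1\big(\GL_2(\Z);\ext^jN\otimes S\big)
\end{equation}
is onto.

Since $k+j$ is even, $-1$ acts trivially on $\ext^jN\otimes S$. So the target of \eqref{eq:onto} is the kernel of the following map of coinvariants:
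\begin{equation}\label{eq:mvbar}
\big(\ext^jN\otimes S\big)_\tau\to\big(\ext^jN\otimes S\big)_{\Sigma_3}\oplus\big(\ext^jN\otimes S\big)_D.
\end{equation}
By Mayer--Vietoris, the source of \eqref{eq:onto} maps onto the kernel of
\begin{equation}\label{eq:mv}
\big(\ext^j\C^3\otimes S\big)_\tau\to\big(\ext^j\C^3\otimes S\big)_{\Sigma_3}\oplus\big(\ext^j\C^4\otimes S\big)_D.
\end{equation}
We must lift each element $z$ of the first kernel to the second.

As a $\Sigma_3$-module, $\C^3=N\oplus\C e$, where $e=(1,1,1)$ spans the kernel of the projection to $N$. As a $D$-module, $\C^4=N\oplus C$, where $C$ is the kernel of the projection to $N$. The plane $C$ is given by $u_i=v_i$. It contains $e$, and $-1\in D$ acts trivially on it.

Lift $z$ using the first splitting. The lift vanishes in the $\Sigma_3$-coinvariants. In the $D$-coinvariants, its component in $\ext^jN\otimes S$ vanishes by \eqref{eq:mvbar}. The summand $\ext^{j-1}N\otimes C\otimes S$ has no coinvariants, because $-1$ acts on it by $-1$. This proves the lemma for $j=1$.

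For $j=2$ there remains a component in $Y=(\ext^2C\otimes S)_D$. We will cancel it by adding a term $e\wedge z'$, with $z'$ in
$$K=\ker\big((N\otimes S)_\tau\to(N\otimes S)_{\Sigma_3}\big).$$
Such a term vanishes in the $\Sigma_3$-coinvariants, and it projects to zero in $(\ext^2N\otimes S)_\tau$. Its component in $Y$ is $(\phi\otimes1)z'$, where $\phi$ is the composite
$$N\subset\C^3\subset\C^4\to C\xrightarrow{\,e\wedge\,}\ext^2C\cong\C.$$
The vector $(1,-1,0)$ projects to $\frac12(1,1,-1,-1)\in C$, so $\phi\neq0$.

It remains to see that $\phi\otimes1\colon K\to Y$ is onto. Let $\ell$ be a functional on $Y$ that kills the image, and regard $\ell$ as a functional on $S$. Then $\phi\otimes\ell$ is a $\Sigma_3$-invariant pairing between $N$ and $S$, of rank at most one. But $N$ is irreducible of dimension two, so a nonzero invariant pairing has rank two. Hence $\ell=0$.
\end{proof}

\subsection{The action of the braid group}
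Now let $F=F_2$, with $H_1(F;\C)=L'$, so that $V(F)=V$. Let $\mathcal M_0\subset\mathcal M(F_2)$ be spanned by the images of $\mathcal M(\Z)$ under all homomorphisms $\Z\to F_2$. It is stable under $\Aut(F_2)$.

Each of these homomorphisms induces a $\GL(L'')$-equivariant map $Z_j\to H_j(\fn;V)$. By Schur's lemma this has the form $z\mapsto v\otimes z$ with $v\in\sym^{k+j}L'$. If $\Z$ is included as a free factor, then it is a retract, and so $v\neq0$. The vectors $v$ span a subspace stable under $\GL_2(\Z)$, which must then be all of $\sym^{k+j}L'$. By Lemma~\ref{lem:circle},
\begin{equation}\label{eq:image}
\psi(\mathcal M_0)=\sym^{k+j}L'\otimes Z.
\end{equation}

Let $B\subset\Aut(F_2)$ be the mapping class group of a torus with one boundary component. It is the braid group on three strands, and it maps onto $\SL_2(\Z)$. Let $\mathfrak p$ be the Malcev Lie algebra of a free nilpotent quotient of $F_2$, and let $\mathbf B$ be the Zariski closure of the image of $B$ in $\Aut(\mathfrak p)$.

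\begin{theorem}[Hain]\label{thm:hain}
For $m>0$, a nonzero cuspidal class in $H^1(\SL_2(\Z);(\sym^mL')^*)$ does not pull back to $B$ into the image of the algebraic group cohomology $H^1(\mathbf B;(\sym^mL')^*)$.
\end{theorem}

This is the dual form of \cite[Theorem 15.4]{H}, which says that the graded image of the relative completion of $B$ is generated by the Eisenstein generators. The reason is that the weight graded pieces of $\mathfrak p$ are sums of Tate twists of symmetric powers of $L'$, whereas cuspidal cohomology has Hodge types $(m+1,0)$ and $(0,m+1)$.

\begin{lemma}\label{lem:braid}
The map $\mathcal C_j\to H^1(B;\mathcal M_0^*)$ induced by $\psi$ is injective.
\end{lemma}
\begin{proof}
We first show that $B$ acts on $\mathcal M(F_2)$ through an algebraic representation of $\mathbf B$, provided that the nilpotency class of $\mathfrak p$ is large.

Filter $V(F)$ by the degree in $H_1(F;\C)$. The groups $F^3$ and $F^4$ act trivially on the quotients. Their homology with coefficients in these quotients is therefore a finite sum of Schur functors of $H_1(F;\C)$. Polynomial functors on free groups are closed under subquotients and extensions. So by Mayer--Vietoris, $\mathcal M$ is a polynomial functor with finite dimensional values.

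Let $q$ be its degree, and let $J$ be the augmentation ideal of $\C[F\times F]=\C[\Hom(F_2,F)]$. The largest quotient of the functor $F\mapsto \C[F\times F]$ that has degree at most $q$ is $\C[F\times F]/J^{q+1}$ \cite{HPV,DPV}. By Yoneda's lemma, $\mathcal M(F_2)$ is then a quotient of a finite sum of copies of $\C[F_2\times F_2]/J^{q+1}$. The action on this module is algebraic, as claimed.

Let $K$ be the kernel of the surjection $\mathcal M_0\to\sym^{k+j}L'\otimes Z$ from \eqref{eq:image}. The kernel of
$$H^1\big(B;(\sym^{k+j}L')^*\big)\otimes Z^*\to H^1(B;\mathcal M_0^*)$$
is the image of $H^0(B;K^*)$ under the connecting map. By Zariski density, $H^0(B;K^*)=H^0(\mathbf B;K^*)$. So this kernel comes from $H^1(\mathbf B;(\sym^{k+j}L')^*)\otimes Z^*$. By Theorem~\ref{thm:hain}, it contains the image of no nonzero element of $\mathcal C_j$.
\end{proof}

\subsection{Completing the proof}
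Let $B$ act on $F_4=F_2*\langle y_1,y_2\rangle$, fixing $y_1$ and $y_2$. This gives a homomorphism $B\ltimes G(F_2)\to\Aut(F_4)$. Its composite with $\rho$ is a map of extensions
$$B\ltimes G(F_2)\to\SL_2(\Z)\ltimes\overline G(F_2)\subset P(\Z).$$

The restriction of $c$ is cuspidal, so it vanishes on $\overline G(F_2)$. Hence the pullback of $c$ to $B\ltimes G(F_2)$ lies in filtration one of the Hochschild--Serre spectral sequence. No differential ends in the column of index one, so the pullback has a leading term in
$$E_\infty^{1,j+1}\subset H^1(B;\mathcal M(F_2)^*).$$
By naturality, this leading term is obtained from the restriction of $c$ by applying the dual of $\psi$.

Now restrict the coefficients from $\mathcal M(F_2)^*$ to $\mathcal M_0^*$. By \eqref{eq:image}, the result is the image of the component of $c$ in $\mathcal C_j$. By Lemma~\ref{lem:braid}, this is nonzero. So $\rho^*c\neq0$, and Theorem~\ref{thm:rank4} is proved. \qed

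\section{Numerical values and remaining cases}
Figure~\ref{fig:values} lists the lower bounds that our theorems give for the Betti numbers of $\Out(F_n)$. With trivial coefficients, the first of our classes lie in $H_{29}(\Out(F_{17});\Q)$ and $H_{32}(\Out(F_{18});\Q)$. For even $n$ the Morita class adds one more dimension in degree $2n-4$, since it is nonzero and lies in the kernel of $\rho_*$.

\begin{figure}[h]
\begin{tabular}{|l|c|c|c|c|c|c|c|c|c|}
\hline
$n$&12&16&17&18&24&25&26&30&37\\
\hline
$H_{n-1}(\Out(F_n);\det)$&2&2&0&2&3&0&2&3&0\\
\hline
$H_{2n-5}(\Out(F_n);\Q)$&0&0&1&0&0&2&0&0&3\\
\hline
$H_{2n-4}(\Out(F_n);\Q)$&0&0&0&1&2&0&2&4&0\\
\hline
\end{tabular}
\caption{Lower bounds for dimensions}\label{fig:values}
\end{figure}

We have not determined the rank of $\rho_*$ in the two top degrees, and our method says nothing about its kernel. There is also a gap of size $O(n/\log n)$ between the two parts of Theorem~\ref{thm:odd}. The computations of \cite{GVW} confirm the following for $3\leq n\leq8$.

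\begin{conjecture}
Let $n\geq3$. Then $H_d(\Out(F_n);\det)=0$ for $d<n-1$, and the dimension of $H_{n-1}(\Out(F_n);\det)$ is that of the space of modular forms of weight $n$.
\end{conjecture}

\end{document}
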